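# Disclinations move with the fluid: the Ericksen–Leslie limit of Q-tensor hydrodynamics with defects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Ericksen–Leslie equations from two-dimensional Q-tensor hydrodynamics for data that contain disclinations, so that the energy diverges as the core size $\varepsilon$ tends to zero. Up to the first collision, weak solutions converge along subsequences to an infinite-energy Ericksen–Leslie flow. Momentum is balanced across the defects, and each defect is transported by the fluid velocity. The result covers the noninertial Qian–Sheng model and the Beris–Edwards model, with unequal elastic constants and no smallness assumption. The transport law also holds for the inertial Qian–Sheng model. We further show that backflow removes the logarithmic divergence of the drag on a defect: a pair at small distance $d$ halves its distance in a time comparable to $d^2$, with no factor $|\log\varepsilon|$.

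## 1. Introduction

The Landau–de Gennes theory can describe disclinations, around which a director field has infinite Oseen–Frank energy. The existing derivations of Ericksen–Leslie theory from Q-tensor hydrodynamics exclude exactly these objects.

**Previous results.**

* *Smooth solutions.* Hilbert expansions justify the limit as long as the director is smooth. This is due to Wang, Zhang and Zhang [WZZ] for the Beris–Edwards model, and to Li and Wang [LW] and Li, Wang and Zeng [LWZ] for the Qian–Sheng model.
* *Bounded energy.* In two dimensions, Kortum [K] and Du, Huang and Wang [DHW] proved global convergence of Ginzburg–Landau approximations. Xin and Zhang [XZ] treated the Beris–Edwards model with one elastic constant and small alignment parameter. Bounded energy allows bubbling but excludes disclinations.
* *Defects without flow.* Vortices of the Ginzburg–Landau heat flow are frozen on bounded time intervals and move on the time scale $|\log\varepsilon|$ (Lin [L], Jerrard and Soner [JS]).
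* *Defects with flow.* Gan, Hu and Lin [GHL] studied a modified Ginzburg–Landau model in which transport is by a nonlocal average of the velocity. They showed that defects follow this averaged field. For the unmodified equations there are formal and numerical studies [KLM, TDY, TS]. In particular, the perturbative calculation of Tang and Selinger [TS] predicts that the fluid velocity at a defect equals the velocity of the defect.

**What is new.** We treat the unmodified equations with disclinations. To our knowledge this is the first rigorous limit theorem in that setting.

* Theorem 1 proves the transport law, although the velocity is only known to lie in $L^2_tH^1_x$.
* Theorem 2 identifies the limit as an Ericksen–Leslie flow, including the balance of momentum at the defects.
* Theorem 3 shows that defects have finite mobility.
* Theorem 4 gives the same conclusions for the Ginzburg–Landau model of Lin and Liu [LL], without the averaging used in [GHL].

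**Scope.** The results are two-dimensional and hold up to the first collision. Convergence is along subsequences, and we do not prove uniqueness for the limit system. For positive rotational inertia we prove only Theorem 1, and the existence of solutions is then a hypothesis.

**Method.** We first show that each dyadic annulus around a defect carries bounded energy. This uses the sublinear extension estimate of Hardt, Kinderlehrer and Lin [HKL], which Canevari [C] applied to Landau–de Gennes minimizers, and a grid argument in the spirit of [ABO]. It does not need the value of the energy of a defect, so anisotropic elasticity causes no difficulty. We then show that a defect can slip a distance $r$ relative to the fluid only by dissipating energy within distance $4r$ of itself. The stress is handled by concentration–cancellation, as in [K], with test fields that are constant near the defects.

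## 2. Setting and results

### 2.1 The energy

All fields depend on $x\in\mathbb T^2=\mathbb R^2/\mathbb Z^2$, and $\partial_3=0$. The tensor $Q$ takes values in the space $\mathbb S_0$ of symmetric traceless $3\times3$ matrices. The velocity $v$ takes values in $\mathbb R^3$, and $u=(v_1,v_2)$. We write $(\nabla v)_{ij}=\partial_jv_i$ and $(\operatorname{div}\sigma)_i=\partial_j\sigma_{ij}$. The symmetric and skew parts of $\nabla v$ are $D$ and $\Omega$.

For $\mathsf a,\mathsf b,\mathsf c>0$ let
$$f(Q)=-\tfrac{\mathsf a}2|Q|^2-\tfrac{\mathsf b}3\operatorname{tr}Q^3+\tfrac{\mathsf c}4|Q|^4+\text{const},\qquad \min f=0 .$$
Its zero set is $\mathcal N=\{s_+(n\otimes n-\frac13\mathrm{Id}):|n|=1\}\cong\mathbb{RP}^2$, and its Hessian is positive definite normal to $\mathcal N$ [WZZ; LWZ, §2]. Hence $f\ge c\operatorname{dist}^2(\cdot,\mathcal N)$. Fix $\delta>0$ so small that on $\mathcal U=\{\operatorname{dist}(\cdot,\mathcal N)\le3\delta\}$ the nearest-point projection $\Pi$ is smooth and
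$$f\le C\operatorname{dist}^2(\cdot,\mathcal N),\qquad |f'|\ge c\operatorname{dist}(\cdot,\mathcal N),\qquad f''\ge-C\operatorname{dist}(\cdot,\mathcal N).\tag{2.1}$$

Let $W(\nabla Q)=\frac12\mathbb A\nabla Q\cdot\nabla Q$ be any positive definite quadratic form with constant coefficients. This covers
$$\tfrac12\big(L_1|\nabla Q|^2+L_2Q_{ij,j}Q_{ik,k}+L_3Q_{ij,k}Q_{ik,j}\big),\qquad L_1>0,\quad L_1+L_2+L_3>0 .$$
Indeed, up to a null Lagrangian we may replace $(L_2,L_3)$ by $(L_2+L_3,0)$ if $L_2+L_3\ge0$, and by $(0,L_2+L_3)$ otherwise. This changes only the pressure below. Put
$$e_\varepsilon=W(\nabla Q)+\varepsilon^{-2}f(Q),\qquad E_\varepsilon(Q;V)=\int_Ve_\varepsilon,\qquad H_\varepsilon=\operatorname{div}(\mathbb A\nabla Q)-\varepsilon^{-2}f'(Q),$$
and $E_\varepsilon(Q)=E_\varepsilon(Q;\mathbb T^2)$. Our $\varepsilon^2$ is the $\varepsilon$ of [LWZ].

Define the $2\times2$ tensors
$$\Sigma_{ij}=\partial_iQ:(\mathbb A\nabla Q)_j,\qquad \Sigma^\circ=\Sigma-W\,\mathrm{Id},\qquad \mathcal T_\varepsilon=\Sigma-e_\varepsilon\mathrm{Id}.$$
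They act on the first two components of vector fields. We have $\operatorname{tr}\mathcal T_\varepsilon=-2\varepsilon^{-2}f$. Differentiation gives $(\operatorname{div}\mathcal T_\varepsilon)_i=H_\varepsilon:\partial_iQ$, so for $Q\in H^2$ and Lipschitz $X$,
$$\int\mathcal T_\varepsilon:\nabla X=-\int H_\varepsilon:(X\cdot\nabla Q).\tag{2.2}$$

Let $g_*(\theta)$ be the non-contractible loop in $\mathcal N$ with director $n_*(\theta)=(\cos\frac\theta2,\sin\frac\theta2,0)$. The energy of one disclination is
$$I(R)=\min\{E_{1/R}(Q;B_1):Q=g_*\text{ on }\partial B_1\},\qquad \ell=\ell_\varepsilon:=I(1/\varepsilon).$$
By scaling, the corresponding minimum of $E_\varepsilon$ on $B_r$ is $I(r/\varepsilon)$. We have
$$0\le I(R')-I(R)\le C\log(R'/R)\quad(R'\ge R),\qquad \lim_{R\to\infty}I(R)=\infty.\tag{2.3}$$
Monotonicity is clear, and the upper bound follows by homogeneous extension. If $I$ were bounded, $g_*$ would have an extension in $H^1(B_1;\mathcal N)$, which is impossible for a non-contractible loop. Thus $1\ll\ell\le C|\log\varepsilon|$.

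### 2.2 The equations

We consider
$$\begin{aligned}\partial_tQ+v\cdot\nabla Q&=\Gamma H_\varepsilon+\mathcal S(Q)\nabla v,\qquad \operatorname{div}v=0,\\ \partial_tv+v\cdot\nabla v+\nabla p&=\operatorname{div}\big(\mathcal V(Q)\nabla v-\mathcal S(Q)^*H_\varepsilon-\Sigma\big).\end{aligned}\tag{2.4}$$
Here $\Gamma>0$. The maps $\mathcal S(Q)$ and $\mathcal V(Q)$ are linear on traceless matrices and polynomial in $Q$. We assume that $\mathcal S(Q)$ takes values in $\mathbb S_0$ and that $\mathcal V(Q)\nabla v:\nabla v\ge\nu|D|^2$ with $\nu>0$.

*The noninertial Qian–Sheng model* is the case $\Gamma=1/\mu_1$, $\mathcal S(Q)\nabla v=[\Omega,Q]-\frac{\mu_2}{2\mu_1}D$ and
$$\mathcal V(Q)\nabla v=\beta_1Q(Q:D)+\Big(\beta_4-\frac{\mu_2^2}{4\mu_1}\Big)D+\frac{\beta_5+\beta_6}2(DQ+QD)+\beta_7(DQ^2+Q^2D).$$
To see this, substitute the $Q$-equation into the viscous stress and use $\beta_6-\beta_5=\mu_2$. The conditions on the viscosities in [LWZ] give $\nu>0$.

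*The Beris–Edwards model*, with any $\xi\in\mathbb R$, is the case $\mathcal V\nabla v=\nu D$ and
$$\mathcal S(Q)\nabla v=[\Omega,Q]+\xi\big(D\bar Q+\bar QD-2\bar Q\,(Q:D)\big),\qquad \bar Q=Q+\tfrac13\mathrm{Id}.$$

A *weak solution* on $[0,T]$ is a distributional solution with $v\in C_wL^2\cap L^2H^1$ and $Q\in CL^2\cap L^\infty H^1\cap L^2H^2$ such that, for all $t$,
$$\tfrac12\|v(t)\|_2^2+E_\varepsilon(Q(t))+\int_0^t\big(\nu\|D\|_2^2+\Gamma\|H_\varepsilon\|_2^2\big)\le\tfrac12\|v(0)\|_2^2+E_\varepsilon(Q(0)).$$
Global weak solutions exist for all finite-energy data; see the Appendix.

The transport law needs much less than (2.4). Fix $T<\infty$ and a sequence $\varepsilon\to0$. Let $v_\varepsilon\in C_wL^2\cap L^2H^1$ and $Q_\varepsilon\in CL^2\cap L^\infty H^1$. We call $(v_\varepsilon,Q_\varepsilon)$ a *dissipative family* with initial energies $\mathcal E_\varepsilon$ if there are functions $G_\varepsilon$ and fixed constants $c_0,C_0,k>0$ such that
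$$\begin{gathered}|\nabla v_\varepsilon|\le G_\varepsilon,\qquad|\partial_tQ_\varepsilon+v_\varepsilon\cdot\nabla Q_\varepsilon|\le C_0(1+|Q_\varepsilon|)^kG_\varepsilon,\\ \tfrac12\|v_\varepsilon(t)\|_2^2+E_\varepsilon(Q_\varepsilon(t))+c_0\int_0^t\|G_\varepsilon\|_2^2\le\mathcal E_\varepsilon\qquad(0\le t\le T).\end{gathered}\tag{D}$$
There are three main examples.

* Weak solutions of (2.4) satisfy (D) with $G_\varepsilon=|\nabla v_\varepsilon|+|H_\varepsilon|$, because $\|\nabla v\|_2^2=2\|D\|_2^2$.
* Solutions of the *inertial* Qian–Sheng model that obey its energy inequality [LWZ, §1.2] satisfy (D), for any inertia $J_\varepsilon\geq0$. Take $G_\varepsilon=|\nabla v|+|\dot Q-\mathcal S(Q)\nabla v|$, where $\dot Q$ is the material derivative, and include $\frac12J_\varepsilon\|\dot Q(0)\|_2^2$ in $\mathcal E_\varepsilon$.
* The gradient flow $\partial_tQ=\Gamma H_\varepsilon$ satisfies (D) with $v\equiv0$.

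Our assumption on the data is the usual one in vortex dynamics.

**(P)** There are $N\ge0$ distinct points $a^0_j$ and a constant $K$, of any size, such that $\mathcal E_\varepsilon\le N\ell+K$. Moreover $v_\varepsilon(0)\rightharpoonup v^0$ in $L^2$ and $Q_\varepsilon(0)\rightharpoonup Q^0$ in $H^1_{\rm loc}(\mathbb T^2\setminus\{a^0_j\})$. The map $Q^0$ is $\mathcal N$-valued and non-contractible on almost every small circle about each $a_j^0$.

Such data exist for every even $N$ and any distinct points. Since $\pi_1(\mathcal N)=\mathbb Z_2$, there is a Lipschitz $\mathcal N$-valued map outside small discs about the $a^0_j$ that equals $g_*$ on each boundary circle. Fill the discs with minimizers. By Lemma 3.3 and Proposition 3.4, after a translation of each core and an adjustment of bounded energy, these data satisfy (P) along a subsequence; details are in Remark 3.6.

### 2.3 Results

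**Theorem 1 (transport).** *Assume (D) and (P). There are a subsequence, a time $T^*\in(0,T]$, fields $v,Q$, and curves $a_j\in C^{1/2}_{\rm loc}([0,T^*);\mathbb T^2)$, with $a_j(0)=a_j^0$ and $a_i(t)\ne a_j(t)$ for $i\neq j$, such that*
$$T^*=T\qquad\text{or}\qquad\liminf_{t\uparrow T^*}\min_{i\ne j}|a_i(t)-a_j(t)|=0,$$
*and the following hold on every interval $[0,T']$ with $T'<T^*$.*

*(a) $v_\varepsilon\rightharpoonup v$ weakly-$*$ in $L^\infty L^2\cap L^2H^1$, and $Q_\varepsilon\to Q$ in $C([0,T'];L^q)$ for all $q<\infty$. For each $t$, $\ell^{-1}e_\varepsilon(Q_\varepsilon(t))\rightharpoonup\sum_j\delta_{a_j(t)}$.*

*(b) For each $t$, $Q(t)\in H^1_{\rm loc}(\mathbb T^2\setminus\{a_j(t)\};\mathcal N)$. It is non-contractible on almost every small circle about $a_j(t)$. Its Dirichlet energy on small dyadic annuli about $a_j(t)$ is uniformly bounded.*

*(c) Uniformly in $0\le s\le t\le T'$,*
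$$a_j(t)-a_j(s)=\lim_{r\to0}\int_s^t\frac1{\pi r^2}\int_{B_r(a_j(\tau))}u(\tau,x)\,dx\,d\tau.\tag{2.5}$$

The existence of the limit in (2.5) is part of the assertion.

The limiting stress scales like $|x-a_j|^{-2}$, so it must be interpreted. Fix $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. For a vector field $\varphi$, a finite set $P$ and small $r$, set
$$\varphi^{P,r}=\varphi-\sum_{p\in P}\chi\Big(\frac{\cdot-p}r\Big)\big(\varphi-\varphi(p)\big).$$
This field is constant near each $p\in P$, and $\|\nabla\varphi^{P,r}\|_\infty\le C\|\nabla\varphi\|_\infty$. With $a=\{a_1,\dots,a_N\}$, define the finite part
$$\operatorname{Pf}\int\Sigma^\circ:\nabla\varphi=\lim_{r\to0}\int\Sigma^\circ(\nabla Q):\nabla\varphi^{a,r}.$$
If $\varphi$ is divergence free and constant near each defect, this is the ordinary integral $\int\Sigma:\nabla\varphi$.

**Theorem 2 (limit equations).** *In Theorem 1, let $(v_\varepsilon,Q_\varepsilon)$ be weak solutions of (2.4). Along a further subsequence, $v_\varepsilon\to v$ and $H_\varepsilon\rightharpoonup H$ in $L^2((0,T')\times\mathbb T^2)$ for all $T'<T^*$. Moreover:*

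*(a) $\partial_tQ+v\cdot\nabla Q=\Gamma H+\mathcal S(Q)\nabla v$ on $(0,T^*)\times\mathbb T^2$, and $Q(0)=Q^0$.*

*(b) For every smooth skew-symmetric matrix field $A$ with compact support away from the trajectories,*
$$\iint H:[A,Q]=-\iint\mathbb A\nabla Q\cdot\nabla[A,Q].$$

*(c) For every divergence-free $\varphi\in C_c^\infty([0,T^*)\times\mathbb T^2;\mathbb R^3)$, the finite part exists for almost every $t$, it belongs to $L^2(dt)$, and*
$$\int v^0\cdot\varphi(0)+\iint\Big[v\cdot\partial_t\varphi+\big(v\otimes v-\mathcal V(Q)\nabla v+\mathcal S(Q)^*H\big):\nabla\varphi\Big]+\int\Big(\operatorname{Pf}\int\Sigma^\circ:\nabla\varphi\Big)dt=0 .$$

This is the Ericksen–Leslie system, written so that the line field need not be orientable. The tangent space to $\mathcal N$ at $Q$ consists of the matrices $[A,Q]$. So (b) says that the tangential part of $H$ is the Oseen–Frank molecular field. The left side of (a) is tangential, so (a) determines the normal part of $H$ from $Q$ and $\nabla v$. Substituting $Q=s_+(n\otimes n-\frac13\mathrm{Id})$ locally gives the director form, with the Leslie and Frank coefficients computed in [LW, WZZ].

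The test fields in (c) need not vanish at the defects. Thus (c) also says that the elastic force on each defect is transmitted to the fluid. For $N=0$ we have $T^*=T$, and we obtain a periodic version of [XZ] for all elastic constants and all $\xi$.

**Theorem 3 (finite mobility).** *Given $K>0$ and $\lambda>1$, there are $d_0,c,C>0$ with the following property. Let $(v_\varepsilon,Q_\varepsilon)$ be weak solutions of (2.4) on $[0,1]$ that satisfy (P) with $N=2$ and*
$$d=|a_1^0-a_2^0|<d_0,\qquad\mathcal E_\varepsilon\le2I(d/\varepsilon)+K .$$
*Then for every limit in Theorem 1 there is a first time $\tau<T^*$ at which $|a_1-a_2|=d/\lambda$, and*
$$c\,d^2\le\tau\le C\,d^2 .$$

Such data exist with the fluid at rest and $K$ independent of $d$ (Remark 3.6). If the same tensors evolve by the gradient flow without hydrodynamics, then by (2.5) the limiting defects do not move at all.

## 3. Static estimates

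Constants $c,C$ may depend on the material coefficients, the constants in (D), $N$, and the energy excess ($K$ or $M$ below). They do not otherwise depend on $\varepsilon$, on $T$, or on the radii $r,\rho$. How small $\varepsilon$ must be may depend on all fixed quantities.

We restrict $H^1$ maps only to almost every circle and almost every grid. By smooth approximation and Fubini's theorem, these restrictions are in $H^1$ and are continuous on the union of the circle and the grid.

Let $V$ be a disc of radius $r$ or a square of side $r$. For $g\in H^1(\partial V)$,
$$\sup_{\partial V}|g|^2\le Cr^{-1}\|g\|_{L^2(\partial V)}^2+C\|g\|_{L^2(\partial V)}\|g'\|_{L^2(\partial V)}.\tag{3.1}$$
If $r\ge\varepsilon$, the right side is at most $C\varepsilon\int_{\partial V}(|g'|^2+\varepsilon^{-2}|g|^2)$.

Call $\partial V$ *regular* for $Q$ if $r\ge\varepsilon$ and $\varepsilon\int_{\partial V}e_\varepsilon\le\delta_1$. By (3.1) we can fix $\delta_1$ so that $\operatorname{dist}(Q,\mathcal N)\le\delta$ on regular curves. A regular curve is *odd* if $\Pi\circ Q$ is non-contractible on it, and *even* otherwise. If a curve is regular for two maps that differ on it by less than $\delta$, its parity is the same for both. Non-contractible loops have length bounded below, so
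$$\int_{\partial B_t}e_\varepsilon\ge c/t\qquad\text{on odd circles.}\tag{3.2}$$

**Lemma 3.1.** *Let $\partial V$ be odd and put $\Lambda=r\int_{\partial V}e_\varepsilon$.*

*(a) $E_\varepsilon(Q;V)\ge I(r/\varepsilon)-C(1+\sqrt\Lambda)$.*

*(b) If $V$ is a disc, there is $Q'$ with the same trace and $E_\varepsilon(Q';V)\le I(r/\varepsilon)+C(1+\sqrt\Lambda)$.*

*Proof.* Rescale so that $r=1$, and let $g$ be the boundary loop. We join $g$ to $g_*$ on the cylinder $S^1\times[0,2]$ with energy at most $C(1+\sqrt\Lambda)$.

On $S^1\times[0,\varepsilon]$ interpolate linearly between $g$ and $\Pi\circ g$. By (2.1) this costs at most $C\varepsilon\Lambda\le C$.

Lift $\Pi\circ g$ to $n:[0,2\pi]\to S^2$, so that $n(2\pi)=-n(0)$. Let $\gamma$ be a shortest geodesic from $n(0)$ to $n_*(0)$. The four paths $n,n_*,\gamma,-\gamma$ define a continuous $S^2$-valued map $m$ on the boundary of the rectangle $[0,2\pi]\times[\varepsilon,2]$. Since $|m|=1$,
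$$\|m\|^2_{H^{1/2}}\le C\|m\|_{L^2}\|m\|_{H^1}\le C(1+\sqrt\Lambda).$$
By the projection argument of [HKL], $m$ has an $S^2$-valued extension with Dirichlet energy at most $C\|m\|_{H^{1/2}}^2$. We recall it. Let $z$ be the harmonic extension and put $\pi_p(y)=(y-p)/|y-p|$. Since $|y|^{-2}$ is locally integrable in $\mathbb R^3$, the average of $\int|\nabla(\pi_p\circ z)|^2$ over $|p|<\frac12$ is at most $C\int|\nabla z|^2$. Take $(\pi_p|_{S^2})^{-1}\circ\pi_p\circ z$ for a good $p$.

The associated $\mathcal N$-valued map has equal traces on the sides $\theta=0$ and $\theta=2\pi$. It therefore completes the map on the cylinder.

For (a), transplant the cylinder to $B_2\setminus V$ and compare with $I(2/\varepsilon)\ge I(1/\varepsilon)$. For (b), transplant it to $B_1\setminus B_{1/2}$ and fill $B_{1/2}$ with a minimizer. ∎

**Lemma 3.2.** *If the set of $t\in(r/2,r)$ for which $\partial B_t(x)$ is odd has measure at least $r/20$, then $E_\varepsilon(Q;B_r(x))\ge I(r/\varepsilon)-C$.*

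*Proof.* Put $y(t)=I(r/2\varepsilon)-C_1-E_\varepsilon(Q;B_t(x))$, where $C_1$ is the constant of Lemma 3.1. This function is nonincreasing, and $y\le C_1\sqrt{r|y'|}$ at odd radii. Suppose $y(r)>0$. Then $(1/y)'\ge1/(C_1^2r)$ at odd radii and $(1/y)'\ge0$ elsewhere. Hence $y(r)\le20C_1^2$. Now use (2.3). ∎

**Lemma 3.3.** *Let $\varepsilon$ be small and $E_\varepsilon(Q)\le N\ell+K$. There is a set $Z$ of at most $N$ points with the following property. Let $E_\varepsilon(Q')\le N\ell+K$, $\|Q'-Q\|_2\le\varepsilon$ and $x\in\mathbb T^2$. For all $t\in(0,\frac14)$ outside a set of measure at most $\ell^{-3}$, the circle $\partial B_t(x)$ is regular for $Q'$ and has the parity of $\#(Z\cap B_t(x))$.*

*Proof.* Let $h=1/\lceil\ell^5\rceil$. By averaging over translations, choose a square grid of mesh $h$ such that the numbers $\Lambda(V)=h\int_{\partial V}e_\varepsilon(Q)$ have sum at most $C\ell$ over all cells $V$. Since $\varepsilon\ell/h\to0$, all cell boundaries are regular.

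By Lemma 3.1 and (2.3), a cell with odd boundary has energy at least $\ell-C\log\ell-C\sqrt\ell$. So there are at most $N$ such cells. Let $Z$ be the set of their centres.

Fix a small $\eta>0$ and call a cell *bad* if $\Lambda(V)>\eta$. There are at most $C\ell/\eta$ bad cells. Discard the radii $t<2h$, the radii for which the circle meets a bad cell, and the radii for which
$$\int_{\partial B_t(x)}\big(e_\varepsilon(Q)+e_\varepsilon(Q')+\varepsilon^{-2}|Q-Q'|^2\big)>\eta/h .$$
The discarded set has measure at most $C\ell h/\eta\le\ell^{-3}$. Each remaining circle is regular for both maps. By (3.1) it has the same parity for both.

Let $V$ be a cell that meets such a circle. The set $\partial V\cup(V\cap\partial B_t)$ is connected and has length at most $8h$, so $Q$ oscillates on it by at most $C\sqrt\eta$. Choose $\eta$ so that this is less than $\delta$. The values then lie in a convex ball contained in $\mathcal U$, and they extend continuously to $V$ with values in that ball. In particular $\partial V$ is even.

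On every other even cell, the boundary values also extend continuously into $\mathcal U$. We obtain a continuous $\mathcal U$-valued map on the disc minus the odd cells inside it, and it agrees with $Q$ on the boundary of this region. The parity formula follows. ∎

We say that $a$ is a *defect of $Q$ at scale $\rho\le\frac14$* if $\partial B_t(a)$ is odd for all $t\in(0,\rho)$ outside a set of measure at most $\ell^{-3}$.

**Proposition 3.4.** *Fix $\rho$ and $M$, and let $\varepsilon$ be small. Let $a_1,\dots,a_N$ be defects of $Q$ at scale $\rho$, with mutual distances at least $2\rho$. Then $E_\varepsilon(Q)\ge NI(\rho/\varepsilon)-C$. If also $E_\varepsilon(Q)\le NI(\rho/\varepsilon)+M$, then*
$$E_\varepsilon\Big(Q;\mathbb T^2\setminus\bigcup_jB_\rho(a_j)\Big)\le C,\qquad\big|E_\varepsilon(Q;B_r(a_j))-I(r/\varepsilon)\big|\le C\quad(\ell^{-2}\le r\le\rho).\tag{3.3}$$
*Moreover, for $\ell^{-1}\le r\le\rho$ and balls centred at $a_j$,*
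$$E_\varepsilon(Q;B_r\setminus B_{r/2})\le C,\qquad\|\nabla Q\|_{L^{4/3}(B_r)}\le Cr^{1/2},\qquad\big\||x-a_j|\nabla Q\big\|_{L^2(B_r)}\le Cr.\tag{3.4}$$

*Proof.* Let $F(r)=E_\varepsilon(Q;B_r(a_j))$. Lemma 3.2 gives $F(r)\ge I(r/\varepsilon)-C$ for $\ell^{-2}\le r\le\rho$. Taking $r=\rho$ for every $j$ gives the total lower bound, the exterior bound, and $F(\rho)\le I(\rho/\varepsilon)+C$. By (2.3), it remains to prove the upper bound in (3.3) for $r\le\rho/4$.

Let $t\in(r,2r)$ be an odd radius. Replace $Q$ in $B_t$ by the map $Q'$ of Lemma 3.1(b). The circles with radii in $(\rho/2,\rho)$ are unchanged. By Lemma 3.2, the new energy in $B_\rho$ is at least $I(\rho/\varepsilon)-C\ge F(\rho)-C$. Therefore
$$F(t)\le E_\varepsilon(Q';B_t)+C\le I(2r/\varepsilon)+C_2+C\sqrt{rF'(t)} .$$
Put $y=F-I(2r/\varepsilon)-C_2$, which is nondecreasing. If $y(r)>0$, then $-(1/y)'\ge c/r$ at the odd radii in $(r,2r)$, and these have measure at least $r/2$. So $y(r)\le C$. This proves (3.3).

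By (3.3) and (2.3), the annulus bound holds for all $r\in[2\ell^{-2},\rho]$. The other two bounds follow by Hölder's inequality and summation over dyadic annuli. The remaining ball $B_{2\ell^{-2}}$ has energy at most $C\ell$. It contributes at most $C\ell^{-1/2}$ and $C\ell^{-3/2}$, respectively. ∎

**Lemma 3.5.** *Fix $r$ and $M$, and let $\varepsilon$ be small. Let $a$ be a defect of $Q$ at scale $r$. Suppose that $E_\varepsilon(Q;B_r(a)\setminus B_{r/2}(a))\le M$ and $E_\varepsilon(Q';B_r(a))\le M$. Then*
$$\int_{B_r(a)}|Q-Q'|\ge c(M)\,r^2.$$

*Proof.* Consider radii $t\in(r/2,r)$. Those that are not odd for $Q$ have measure at most $\ell^{-3}$. Those that are odd for $Q'$ have measure less than $r/20$, by Lemma 3.2 and (2.3). Those with $\int_{\partial B_t}(e_\varepsilon(Q)+e_\varepsilon(Q'))>20M/r$ have measure at most $r/10$.

The remaining radii have measure at least $r/4$. Each such circle is odd for $Q$ and even for $Q'$, so $|Q-Q'|\ge\delta$ at some point of it. By the Cauchy–Schwarz inequality, $|Q-Q'|\ge\delta/2$ on an arc of length $c(M)r$. Integrate in $t$. ∎

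The Gagliardo–Nirenberg inequality shows that $E_\varepsilon(Q)\le C\ell$ implies
$$\|\operatorname{dist}(Q,\mathcal N)\|_q\le C_q\,\varepsilon^{2/q}\ell^{1/2}\to0\qquad(2\le q<\infty).\tag{3.5}$$
Hence $\|(1+|Q|)^k\|_{L^q(B_r)}\le Cr^{2/q}$ for fixed $r$ and small $\varepsilon$. This replaces a maximum principle, which (2.4) need not have.

**Remark 3.6 (admissible data).** The construction after (P), with two discs, gives maps of energy at most $2\ell+C$. Choose the fixed exterior map to be homogeneous near the two discs. By Lemma 3.3 each disc has exactly one point $z_\varepsilon$ of $Z$ within distance $o(1)$, and this point is a defect at a fixed scale.

For any small fixed $r$, Proposition 3.4 gives an odd circle $\partial B_t(z_\varepsilon)$ with $t\in(r/4,r/2)$, $\Lambda\le C$, and enclosed energy at most $I(r/\varepsilon)+C$. Attach the cylinder from the proof of Lemma 3.1 outside this circle, and translate $z_\varepsilon$ to the origin. We obtain a *centred core*: a map on $B_r$ with boundary values $g_*$, energy at most $I(r/\varepsilon)+C$, and a defect at $0$. Its energy is bounded away from $0$.

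Filling the discs about the $a_j^0$ with centred cores gives (P) along a subsequence. For Theorem 3, rescale by $d$ a fixed exterior map with two holes that is constant outside a disc, and fill the holes in the same way.

## 4. Proof of Theorem 1

**Step 1: approximate trajectories.** Choose a finite partition $(t_i)$ of $[0,T]$, depending on $\varepsilon$, such that $\|Q_\varepsilon(t)-Q_\varepsilon(t_i)\|_2\le\varepsilon$ on $[t_i,t_{i+1}]$. Let $Z_i$ be the set given by Lemma 3.3 for $Q_\varepsilon(t_i)$.

By (3.1), weak $H^1$ convergence on an annulus implies uniform convergence on its circles, in measure with respect to the radius. So (P) implies that, for small $\varepsilon$, most circles in any fixed small annulus about $a_j^0$ are odd. Hence $Z_0$ has exactly $N$ points, and they converge to the $a_j^0$.

Suppose $Z_i$ consists of $N$ points at mutual distances at least $1/\ell$. Both $Z_i$ and $Z_{i+1}$ describe the parities of $Q_\varepsilon(t_{i+1})$. About each point of $Z_i$ there is a circle of radius less than $\ell^{-2}$ to which both descriptions apply. This circle is odd, so it encloses a point of $Z_{i+1}$. Thus $Z_{i+1}$ also has exactly $N$ points, and it inherits a labelling.

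Let $a^\varepsilon_j(t)$ be the $j$-th point of $Z_i$ for $t\in[t_i,t_{i+1})$. These curves are right-continuous and piecewise constant, with jumps at most $\ell^{-2}$. They are defined until two of them come within $1/\ell$.

**Step 2: bounds.** Fix $\rho$, and let $[0,S]$ be an interval on which the $a_j^\varepsilon$ have mutual distances at least $2\rho$. They are then defects of $Q_\varepsilon(t)$ at scale $\rho$. By (2.3) there is $M$ such that
$$\mathcal E_\varepsilon\le NI(\rho/\varepsilon)+M.\tag{4.1}$$
Proposition 3.4 applies at every time in $[0,S]$. Together with (D) it gives
$$\sup_{[0,S]}\|v_\varepsilon\|_2^2+\int_0^S\|G_\varepsilon\|_2^2\le C.\tag{4.2}$$
The constants depend on $\rho$ only through $M$.

**Step 3: the slip estimate.** Fix $r\le\rho/4$. Write $a=a_j^\varepsilon$, lifted to $\mathbb R^2$, and let $\bar u(\tau)$ be the mean of $u_\varepsilon(\tau)$ over $B_r(a(\tau))$. We claim that for small $\varepsilon$ and $0\le s\le t\le S$,
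$$\Big|a(t)-a(s)-\int_s^t\bar u\Big|\le2r+Cr^{-1/2}\int_s^t\|G_\varepsilon(\tau)\|_{L^{4/3}(B_{4r}(a(\tau)))}\,d\tau.\tag{4.3}$$

Put $y(\tau)=a(\tau)-\int_0^\tau\bar u$. Let $s_0=s$, and let $s_{i+1}$ be the first time after $s_i$ at which $|y-y(s_i)|\ge2r$. There are finitely many such times in $[s,t]$. The jumps of $y$ are smaller than $r$, so $|y-y(s_i)|\le3r$ on $[s_i,s_{i+1}]$.

On this interval use the moving centre $b(\tau)=a(s_i)+\int_{s_i}^\tau\bar u$, and put $\widetilde Q(\tau,z)=Q_\varepsilon(\tau,b(\tau)+z)$. Note that $a(\tau)-b(\tau)=y(\tau)-y(s_i)$. At time $s_i$, the map $\widetilde Q$ has a defect at $0$. At time $s_{i+1}$, the ball $B_r(b)$ lies in $B_{4r}(a)\setminus B_r(a)$, so its energy is bounded by (3.4). Lemma 3.5 and the chain rule give
$$cr^2\le\int_{B_r}|\widetilde Q(s_{i+1})-\widetilde Q(s_i)|\le\int_{s_i}^{s_{i+1}}\!\!\int_{B_{4r}(a(\tau))}\Big(C_0(1+|Q_\varepsilon|)^kG_\varepsilon+|u_\varepsilon-\bar u|\,|\nabla Q_\varepsilon|\Big).$$

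On $B_{4r}(a(\tau))$ we have, by (3.5), (3.4) and the Sobolev–Poincaré inequality,
$$\|(1+|Q_\varepsilon|)^k\|_{4}\le Cr^{1/2},\qquad\|\nabla Q_\varepsilon\|_{4/3}\le Cr^{1/2},\qquad\|u_\varepsilon-\bar u\|_4\le C\|G_\varepsilon\|_{4/3}.$$
Therefore
$$|y(s_{i+1})-y(s_i)|\le3r\le Cr^{-1/2}\int_{s_i}^{s_{i+1}}\|G_\varepsilon\|_{L^{4/3}(B_{4r}(a(\tau)))}\,d\tau .$$
Sum over $i$. The last, incomplete interval contributes at most $2r$. This proves (4.3).

**Step 4: the limit curves.** By (4.2), $|\bar u|\le C/r$. Also $r^{-1/2}\|G_\varepsilon\|_{L^{4/3}(B_{4r})}\le C\|G_\varepsilon\|_2$. So (4.3) gives
$$|a_j^\varepsilon(t)-a_j^\varepsilon(s)|\le2r+C|t-s|/r+C|t-s|^{1/2}.\tag{4.4}$$

For each small dyadic $\rho$, stop the curves at the first time $S_\rho^\varepsilon$ at which two of them are closer than $3\rho$, or at $T$ if there is no such time. By (4.4) the stopped curves are asymptotically equicontinuous. Along a diagonal subsequence they converge uniformly, and $S^\varepsilon_\rho\to S_\rho$, for every such $\rho$. Taking $r=|t-s|^{1/2}$ in the limit of (4.4), we get on $[0,S_\rho]$
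$$|a_j(t)-a_j(s)|\le C|t-s|^{1/2}\qquad(|t-s|\le\rho^2/16).\tag{4.5}$$

If $S_\rho<T$, the minimal distance at time $S_\rho$ equals $3\rho$. In that case $0<S_\rho<S_{\rho/2}$. So $T^*=\sup_\rho S_\rho$ satisfies the stated alternative. For each $T'<T^*$, Steps 2 and 3 apply on $[0,T']$ with some fixed $\rho$.

**Step 5: parts (a) and (b).** By (3.3)–(3.5), $Q_\varepsilon$ is bounded in $L^\infty W^{1,4/3}$. By (D) and (4.2), $\partial_tQ_\varepsilon$ is bounded in $L^2L^1$. Hence $Q_\varepsilon$ is precompact in $CL^1$, and by (3.5) in every $CL^q$. The limit is $\mathcal N$-valued. Weak compactness of $v_\varepsilon$ follows from (4.2).

The convergence of the energy measures and the bounds in (b) follow from (3.3) and (3.4). Non-contractibility passes to the limit by the convergence on circles used in Step 1.

**Step 6: part (c).** Along a subsequence, $G_\varepsilon^{4/3}\rightharpoonup g$ in $L^{3/2}((0,T')\times\mathbb T^2)$. Let
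$$\mathcal B_r=\{(\tau,x):0<\tau<T',\ |x-a_j(\tau)|<5r\}.$$
Let $\varepsilon\to0$ in (4.3) with $r$ fixed. The left side converges to the corresponding expression for $(a_j,u)$. By Hölder's inequality, the upper limit of the right side is at most
$$2r+C_Tr^{-1/2}\Big(\iint_{\mathcal B_r}g\Big)^{3/4}\le2r+C_T\|g\|_{L^{3/2}(\mathcal B_r)}^{3/4}.$$
This bound is independent of $s,t$ and tends to zero as $r\to0$. ∎

## 5. Proof of Theorem 2

**Lemma 5.1.** *There is $\eta_0>0$ with the following property. If $E_\varepsilon(Q_\varepsilon;B_{2r})\le\eta_0$ and $\|H_\varepsilon\|_2\le L$, then, as $\varepsilon\to0$, $Q_\varepsilon$ is bounded in $H^2(B_r)$ and $\varepsilon^{-2}\int_{B_r}f(Q_\varepsilon)\to0$.*

*Proof.* We drop the subscript on $Q_\varepsilon$. For $x\in B_{3r/2}$, the map $\widehat Q(y)=Q(x+\varepsilon y)$ satisfies $E_1(\widehat Q;B_2)\le\eta_0$. It solves
$$\operatorname{div}(\mathbb A\nabla\widehat Q)=f'(\widehat Q)+\widehat H,\qquad\|\widehat H\|_{L^2(B_2)}\le\varepsilon L\le1.$$
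By Sobolev embedding and interior elliptic estimates, $\widehat Q$ is uniformly bounded in $H^2(B_1)\subset C^{1/2}$. Since $\int f(\widehat Q)\le\eta_0$, a small $\eta_0$ forces $\operatorname{dist}(Q,\mathcal N)\le\delta$ on $B_{3r/2}$.

Put $F=\varepsilon^{-2}f'(Q)=\operatorname{div}(\mathbb A\nabla Q)-H_\varepsilon$. By (2.1), on $B_{3r/2}$,
$$\varepsilon^{-2}f''(Q)\ge-C|F|\ge-C(|\nabla^2Q|+|H_\varepsilon|).$$
Let $\zeta$ be a cutoff supported in $B_{3r/2}$ and equal to $1$ on $B_r$. Test $\operatorname{div}(\mathbb A\nabla Q)=H_\varepsilon+F$ with $\partial_i(\zeta^2\partial_iQ)$. The term containing $F$ equals $-\varepsilon^{-2}\int\zeta^2f''(Q)[\partial_iQ,\partial_iQ]$. Young's inequality gives
$$\int\zeta^2|\nabla^2Q|^2\le C\int\zeta^2|\nabla Q|^4+CL^2+C\int|\nabla\zeta|^2|\nabla Q|^2 .$$
The embedding $W^{1,1}\subset L^2$, applied to $\zeta|\nabla Q|^2$, gives
$$\int\zeta^2|\nabla Q|^4\le C\eta_0\int\big(\zeta^2|\nabla^2Q|^2+|\nabla\zeta|^2|\nabla Q|^2\big).$$
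For small $\eta_0$ the second derivatives can be absorbed. Thus $\nabla^2Q$ and $F$ are bounded in $L^2(B_r)$. Finally, $\varepsilon^{-2}f\le C\varepsilon^2|F|^2$. ∎

**Lemma 5.2.** *Let $Q_\varepsilon\in H^2$ satisfy all the hypotheses of Proposition 3.4, with fixed $\rho,M$ and defect sets $a^\varepsilon$. For smooth $\varphi$,*
$$\Big|\int\mathcal T_\varepsilon:\nabla\varphi\Big|\le C(1+\|H_\varepsilon\|_2)\|\nabla\varphi\|_\infty.\tag{5.1}$$
*Suppose also that $a^\varepsilon\to a$, $Q_\varepsilon\to Q$ in $L^2$, and $\|H_\varepsilon\|_2\le L$. Then the finite part exists and*
$$\int\mathcal T_\varepsilon:\nabla\varphi\to\operatorname{Pf}\int\Sigma^\circ:\nabla\varphi.\tag{5.2}$$
*For smooth skew-symmetric $A$ supported away from $a$,*
$$\int H_\varepsilon:[A,Q_\varepsilon]\to-\int\mathbb A\nabla Q\cdot\nabla[A,Q].\tag{5.3}$$

*Proof.* By (2.2) and the last bound in (3.4), for $\ell^{-1}\le r\le\rho$,
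$$\Big|\int\mathcal T_\varepsilon:\nabla(\varphi-\varphi^{a^\varepsilon,r})\Big|\le Cr\|H_\varepsilon\|_2\|\nabla\varphi\|_\infty.\tag{5.4}$$
The energy on the support of $\nabla\varphi^{a^\varepsilon,\rho}$ is bounded. So (5.4) with $r=\rho$ gives (5.1).

The claimed limits depend only on $(Q,a)$, so we may pass to subsequences. Assume that $e_\varepsilon\,dx$ converges to a Radon measure on $\mathbb T^2\setminus a$. Its atoms of mass at least $\eta_0$ form a set $P$ that is locally finite in $\mathbb T^2\setminus a$. By Lemma 5.1, away from $a\cup P$ we have $Q_\varepsilon\to Q$ in $H^1_{\rm loc}$ and $\mathcal T_\varepsilon\to\Sigma^\circ(\nabla Q)$ in $L^1_{\rm loc}$.

First let $\psi$ be smooth and constant near each $a_j$. The set $P'=P\cap\operatorname{supp}\nabla\psi$ is finite. For small $\sigma$, the support of $\nabla\psi^{P',\sigma}$ avoids $a\cup P$, so
$$\int\mathcal T_\varepsilon:\nabla\psi^{P',\sigma}\to\int\Sigma^\circ:\nabla\psi^{P',\sigma}.$$
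The energy is bounded near $P'$. By (2.2), replacing $\psi^{P',\sigma}$ by $\psi$ changes the left side by $O(\sigma)$, uniformly in $\varepsilon$. It changes the right side by $o(1)$ as $\sigma\to0$, because $\nabla Q\in L^2$ near $P'$. Hence
$$\int\mathcal T_\varepsilon:\nabla\psi\to\int\Sigma^\circ:\nabla\psi.$$

Apply this to $\psi=\varphi^{a,r}$. For fixed $r$ we have $\varphi^{a^\varepsilon,r}\to\varphi^{a,r}$ in $C^1$, and both gradients vanish on the balls $B_{r/4}(a_j)$. With (5.4) this gives
$$\limsup_{\varepsilon\to0}\Big|\int\mathcal T_\varepsilon:\nabla\varphi-\int\Sigma^\circ:\nabla\varphi^{a,r}\Big|\le CLr\|\nabla\varphi\|_\infty .$$
So the second integral is Cauchy as $r\to0$, and (5.2) follows.

For (5.3), rotation invariance of $f$ gives $f'(Q):[A,Q]=0$ for every $Q$. Therefore
$$\int H_\varepsilon:[A,Q_\varepsilon]=-\int\mathbb A\nabla Q_\varepsilon\cdot\nabla[A,Q_\varepsilon].$$
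By strong convergence, (5.3) holds with $A$ replaced by
$$A^\sigma=\Big(1-\sum_{p\in P\cap\operatorname{supp}A}\chi\Big(\frac{\cdot-p}\sigma\Big)\Big)A .$$
Replacing $A^\sigma$ by $A$ changes the left side of (5.3) by $O(\sigma)$ for small $\varepsilon$, by (3.5). It changes the right side by at most $C\sum_p\big(\|\nabla Q\|_{L^2(B_\sigma(p))}+\|\nabla Q\|^2_{L^2(B_\sigma(p))}\big)$. Let $\sigma\to0$. ∎

*Proof of Theorem 2.* Fix $T'<T^*$. By (4.2) we may assume that $H_\varepsilon\rightharpoonup H$ in $L^2$. For divergence-free $\varphi$ we have $\Sigma:\nabla\varphi=\mathcal T_\varepsilon:\nabla\varphi$. By (5.1), (4.2) and (3.5), $\partial_tv_\varepsilon$ is bounded in $L^2H^{-3}$. The Aubin–Lions lemma gives $v_\varepsilon\to v$ in $L^2L^2$.

Polynomials in $Q_\varepsilon$ converge in every $CL^q$. So every term in (2.4) except the elastic stress passes to the limit. This proves (a).

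For the stress, put $g_\varepsilon(t)=\int\mathcal T_\varepsilon:\nabla\varphi$. By (5.1) these functions are bounded in $L^2(0,T')$. By Fatou's lemma, $\liminf_\varepsilon\|H_\varepsilon(t)\|_2<\infty$ for almost every $t$. At these times Lemma 5.2 shows that $g(t)=\operatorname{Pf}\int\Sigma^\circ:\nabla\varphi$ exists. The same lemma shows that, for every $L$,
$$(g_\varepsilon-g)\,\mathbf 1_{\{\|H_\varepsilon(t)\|_2\le L\}}\to0\qquad\text{for almost every }t .$$
The set $\{t:\|H_\varepsilon(t)\|_2>L\}$ has measure at most $C/L^2$. Thus $g_\varepsilon\to g$ in measure. The $L^2$ bound then gives $g\in L^2$ and $g_\varepsilon\to g$ in $L^1$. This proves (c).

Apply the same argument to $g_\varepsilon(t)=\int H_\varepsilon:[A,Q_\varepsilon]$, using (5.3). Since also $\int g_\varepsilon\,dt\to\iint H:[A,Q]$, we obtain (b). ∎

## 6. Proof of Theorem 3

Put $\rho=d/(4\lambda)$. By (2.3), inequality (4.1) holds with $M=M(K,\lambda)$. Let $S<T^*$ be such that $|a_1-a_2|\ge d/\lambda$ on $[0,S]$. For small $\varepsilon$ we have $|a_1^\varepsilon-a_2^\varepsilon|\ge3\rho$ there. So (3.3), (3.4), (4.2) and (4.5) hold on $[0,S]$ with constants independent of $d$. All constants in this section are independent of $d$.

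We shall prove that
$$S\le Cd^2.\tag{6.1}$$
This implies the theorem. Choose $d_0$ with $Cd_0^2<1$. If the distance never reached $d/\lambda$, Theorem 1 would give $T^*=1$, contradicting (6.1). So $\tau$ exists and $\tau\le Cd^2$. By (4.5), either $\tau\ge\rho^2/16$ or $d-d/\lambda\le C\sqrt\tau$. In both cases $\tau\ge cd^2$.

Below, $\varepsilon$ is small, and we omit it from $Q_\varepsilon$, $v_\varepsilon$ and $a_j^\varepsilon$.

**Step 1: the pair stays together.** Let $R_0=\min(\frac12|a_1-a_2|,\frac14)$. The annulus $\rho<|x-a_1|<R_0$ lies outside both balls $B_\rho(a_j)$. By Lemma 3.3 its circles are odd, apart from a set of radii of measure at most $\ell^{-3}$. By (3.2) and (3.3), $\log(R_0/\rho)\le C$. For small $d_0$ this gives $|a_1-a_2|\le Cd$. Hence both balls $B_\rho(a_j)$ lie in $B_R(a_1)$, where $R=Cd$.

**Step 2: the core carries potential energy.** Let $\mu$ be a large constant, and put $r=\rho/\mu$ and $\varepsilon'=\varepsilon/\mu$. By (3.2) and (3.3),
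$$E_\varepsilon(Q;B_r(a_1))\le I(\rho/\varepsilon)+C-c\log\mu .$$
By (3.4), at least half of the circles with radii in $(r/2,r)$ are odd and satisfy $\int_{\partial B_t}e_\varepsilon\le C/r$. These circles are also regular for the parameter $\varepsilon'$. Lemma 3.2 gives
$$E_{\varepsilon'}(Q;B_r(a_1))\ge I(r/\varepsilon')-C=I(\rho/\varepsilon)-C .$$
The constants here do not depend on $\mu$. Subtracting,
$$(\mu^2-1)\,\varepsilon^{-2}\int_{B_r(a_1)}f\ge c\log\mu-C.$$
Fixing $\mu$ large, we find $c_1>0$ such that
$$\varepsilon^{-2}\int_{B_\rho(a_1)}f(Q)\ge c_1\qquad\text{on }[0,S].$$

**Step 3: a dilation inequality.** Let $m\ge3$. Define $\psi(s)=1$ for $s\le R$, $\psi(s)=1-\log(s/R)/\log m$ for $R\le s\le mR$, and $\psi(s)=0$ for $s\geq mR$. Put $X=\psi(|x-a_1|)(x-a_1)$. Since $\operatorname{tr}\mathcal T_\varepsilon=-2\varepsilon^{-2}f$ and the energy outside $B_R(a_1)$ is bounded,
$$-\int\mathcal T_\varepsilon:\nabla X\ge2c_1-\frac C{\log m}\ge c_1\tag{6.2}$$
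for a fixed large $m$. We take $d_0$ so small that $mR<\frac14$.

**Step 4: a divergence-free replacement.** Let $\eta\in(0,\frac18)$. By (4.5) and uniform convergence of the curves, there is $\theta=\theta(\eta)>0$ such that $|a_j(t)-a_j(t_0)|\le\eta\rho$ on every interval $\mathcal I=[t_0,t_0+\theta d^2]\subset[0,S]$.

For $z\in\mathbb R^2$, let $l_z$ be the affine function that vanishes at $a_2(t_0)$ and satisfies $\nabla^\perp l_z=z$. Define the horizontal divergence-free field
$$Y[z]=\nabla^\perp\Big(\chi\Big(\frac{x-a_2(t_0)}\rho\Big)l_z(x)\Big).$$
For $t\in\mathcal I$, it equals $z$ near $a_2(t)$ and vanishes near $a_1(t)$. Its gradient is at most $C|z|/\rho$, and it is supported outside the balls $B_{\rho/4}(a_j(t))$, where the energy is bounded.

Put $z(t)=a_2(t)-a_1(t)$. The field $X-Y[z(t)]$ vanishes at both defects. It has Lipschitz constant at most $C$ and size at most $Cd$. By (2.2), (3.3) and (3.4), for almost every $t\in\mathcal I$,
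$$\Big|\int\mathcal T_\varepsilon:\nabla\big(X-Y[z(t)]\big)\Big|\le Cd\|H_\varepsilon\|_2,\qquad\Big|\int\mathcal T_\varepsilon:\nabla Y[z(t)-z(t_0)]\Big|\le C\eta .$$
Fix $\eta$ so that the last bound is at most $c_1/2$. By (6.2), the time-independent field $Y=Y[z(t_0)]$ satisfies
$$\int\Sigma:\nabla Y\le-\frac{c_1}2+Cd\|G_\varepsilon\|_2\qquad\text{a.e. on }\mathcal I.\tag{6.3}$$

**Step 5: dissipation.** Test the momentum equation with $Y$:
$$\frac d{dt}\int v\cdot Y=-\int(v\cdot\nabla v)\cdot Y-\int\big(\mathcal V(Q)\nabla v-\mathcal S(Q)^*H_\varepsilon\big):\nabla Y+\int\Sigma:\nabla Y .$$
We have $\|Y\|_\infty\le Cd$ and $\|\nabla Y\|_\infty\le C$, and $Y$ is supported in a ball of radius $\rho$. By (4.2) and (3.5), the first two terms on the right are at most $Cd\|G_\varepsilon\|_2$. With (6.3),
$$\frac{c_1}2\le-\frac d{dt}\int v\cdot Y+Cd\|G_\varepsilon\|_2 .$$
The stream function of $Y$ has $L^2$ norm at most $Cd^3$, so $|\int v\cdot Y|\le Cd^3\|G_\varepsilon\|_2$. Multiply by $\sin\big(\pi(t-t_0)/(\theta d^2)\big)$ and integrate by parts over $\mathcal I$. Since $\theta$ is now fixed,
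$$cd^2\le Cd\int_{\mathcal I}\|G_\varepsilon\|_2\le Cd^2\Big(\int_{\mathcal I}\|G_\varepsilon\|_2^2\Big)^{1/2}.$$
So every interval of length $\theta d^2$ in $[0,S]$ dissipates at least a fixed amount of energy. By (4.2), $[0,S]$ contains at most $C$ disjoint intervals of this length. This proves (6.1). ∎

## 7. The Ginzburg–Landau model

The model of Lin and Liu [LL], for $w:\mathbb T^2\to\mathbb R^2$, is
$$\partial_tw+v\cdot\nabla w=\Delta w+\varepsilon^{-2}(1-|w|^2)w,$$
$$\partial_tv+v\cdot\nabla v+\nabla p=\nu\Delta v-\operatorname{div}(\nabla w\odot\nabla w),\qquad\operatorname{div}v=0.$$
It has the form (2.4) with $\mathcal N=S^1$, $W=\frac12|\nabla w|^2$, $f=\frac14(1-|w|^2)^2$ and $\mathcal S=0$.

**Theorem 4.** *Theorems 1–3 hold for this model, with $I(R)=\pi\log R$ and with $[A,Q]$ replaced by $Aw$ for skew-symmetric $2\times2$ fields $A$.*

*Proof.* Read "odd" as "of nonzero degree" and "even" as "of degree zero". The topology of $\mathbb{RP}^2$ was used only in Lemmas 3.1 and 3.3.

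For Lemma 3.1(a) we use the lower bound given by the ball construction of Jerrard [J] and Sandier [S]. It states that if $|w|=1$ within distance $\sigma$ of the boundary of a disc or square, and the boundary degree is nonzero, then the energy is at least $\pi\log(\sigma/\varepsilon)-C$.

Rescale to $r=1$. Attach to $V$ the interpolation layer of Lemma 3.1. Then attach a collar of width $\sigma=1/(1+\Lambda)$ on which the map is radially constant. This costs at most $C$. So
$$E_\varepsilon(w;V)\ge\pi\log(1/\varepsilon)-\pi\log(1+\Lambda)-C,$$
which implies Lemma 3.1(a).

Lemma 3.1(b) was used only for the upper bound in (3.3). Here, on a regular circle of nonzero degree, (3.1) gives
$$\int_{\partial B_t}e_\varepsilon\ge\frac\pi t\big(1-C\sqrt{\varepsilon/t}\big).$$
Hence $E_\varepsilon(w;B_\rho\setminus B_r)\ge\pi\log(\rho/r)-1$ for $r\ge\ell^{-2}$. Subtracting this from $E_\varepsilon(w;B_\rho)\le I(\rho/\varepsilon)+C$ gives the upper bound.

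In Lemma 3.3, each point of $Z$ now carries the nonzero degree of its cell. The same proof shows that the degree of a circle is the sum of the enclosed degrees. All remaining arguments are unchanged. ∎

## Appendix. Existence of weak solutions

Fix $\varepsilon$. Let $P_n$ be Fourier truncation, let $\mathbb P$ be the Leray projection, and put $H_n=P_nH_\varepsilon(Q_n)$. With truncated initial data, solve the ordinary differential equations
$$\partial_tQ_n=P_n\big(\Gamma H_n+\mathcal S(Q_n)\nabla v_n-v_n\cdot\nabla Q_n\big),$$
$$\partial_tv_n=P_n\mathbb P\Big(\operatorname{div}\big(\mathcal V(Q_n)\nabla v_n-\mathcal S(Q_n)^*H_n\big)-v_n\cdot\nabla v_n-H_n:\nabla Q_n\Big).$$
Test with $-H_n$ and $v_n$. The coupling terms cancel, which gives the energy inequality and global existence.

Since $f'(Q_n)$ is bounded in $L^\infty L^2$, ellipticity bounds $Q_n$ in $L^2H^2$. Both time derivatives are bounded in $L^2H^{-2}$. By the Aubin–Lions lemma, along a subsequence, $v_n$ converges in $L^2L^2\cap C_wL^2$, and $Q_n$ converges in $L^2H^1$ and in every $CL^q$. Also $H_n\rightharpoonup H_\varepsilon(Q)$ in $L^2L^2$.

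All terms therefore pass to the limit. By (2.2), $H_\varepsilon:\nabla Q$ differs from $\operatorname{div}\Sigma$ by a gradient. The energy inequality follows by lower semicontinuity.
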